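\documentclass[11pt, letterpaper]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath, amssymb, amsthm, mathtools}
\usepackage{thmtools}
\usepackage{thm-restate}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}

\newcommand{\bigO}{\mathcal{O}}
\newcommand{\ind}{\mathbf{1}}

\title{Online bipartite matching with departures:\\ constant load with polyloglogarithmic recourse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider online bipartite matching with recourse when clients may leave as well as arrive.
At most $n$ clients are present at once, and they can always be matched to distinct servers.
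Maintaining an actual matching can cost $\Omega(n)$ reassignments per update, so one allows a constant number of clients on each server.
Then $\bigO(\log n)$ reassignments per update suffice, as has been known since the 1990s.
This bound was very recently improved for clients with two admissible servers, which is the dynamic edge orientation problem.

Our main result is an exponential improvement for arbitrary bipartite graphs.
We give a randomized online algorithm that always has constant load and makes $\bigO((\log\log n)^3)$ expected amortized reassignments against an oblivious adversary, regardless of the degrees of the clients.
We also show that the recourse cannot be constant, or even of order $\log^* n$: with constant load, $\Omega(\log^{(3)} n/\log^{(4)} n)$ amortized reassignments are necessary, even if all updates are known in advance.
\end{abstract}

\section{Introduction}

In online bipartite matching with recourse, a set of servers is fixed, and clients appear one at a time, each with a list of servers that can serve it.
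Earlier decisions may be revised, and the quantity to be minimized is the number of revisions, called the \emph{recourse}.
The model goes back to Grove, Kao, Krishnan, and Vitter~\cite{GKKV95}, and it is motivated by hashing, scheduling, and data storage~\cite{CDKL09}.

Most of the work on this model assumes that clients never leave.
Bernstein, Holm, and Rotenberg~\cite{BHR19} proved that shortest augmenting paths then maintain a maximum matching with amortized recourse $\bigO(\log^2 n)$, and $\Omega(\log n)$ is necessary~\cite{GKKV95}.
Balig\'acs, Bosek, Putra, Soko{\l}owski, and Zych-Pawlewicz~\cite{BBPSZ26} showed that $\log^2 n$ is the correct order if an adversary may replace the matching after every arrival.
Thus an analysis that must work for every current matching cannot do better.
All logarithms disappear if a server may take a constant number of clients: the amortized recourse then drops to $\bigO(1)$~\cite{GKS14,BKPPS17}.

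In the applications, however, jobs terminate and keys are deleted.
Once departures are allowed, some slack in the capacities is indispensable.
To see this, take servers $s_0,\dots,s_k$ and clients $c_1,\dots,c_k$, where $c_i$ accepts $s_{i-1}$ and $s_i$.
Let one further client repeatedly arrive and leave, accepting alternately only $s_0$ and only $s_k$.
Each of its arrivals after the first moves all $k$ other clients.
The natural question is therefore the following.
\begin{quote}
\emph{Suppose that the present clients can always be matched. How much recourse is needed to serve them with a constant number of clients per server?}
\end{quote}
This is the problem of online load balancing for temporary unit jobs with assignment restrictions.
Without recourse, the load can be forced to be polynomial~\cite{ABK94}.
Phillips and Westbrook~\cite{PW98} achieved logarithmic load with constant amortized recourse, and Westbrook~\cite{W00} achieved constant load with logarithmic amortized recourse; see also~\cite{GKS14}.
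The latter bound also follows from shortest augmenting paths, which have logarithmic length when capacities are doubled.
We know of no better published bound for constant load in general bipartite graphs.

If every client has two neighbors, clients are edges and the question asks for a dynamic orientation of low out-degree.
Here the logarithmic bound of Brodal and Fagerberg~\cite{BF99} stood for constant out-degree until very recently; see~\cite{HTZ14} for trade-offs with larger out-degree.
It has now been improved by Hiken and Wein~\cite{HW26}, then to $\bigO(\log\log n)$~\cite{LL26}, and to iterated-logarithmic bounds~\cite{IL26}.
These are the results closest to ours.
The two-neighbor case has a special feature: an evicted client has only one place to go.
Because of this, a simple online algorithm is constant-competitive against offline solutions~\cite{BF99}, and it suffices to construct the latter.
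A client with many neighbors must instead search for a good server.
The known general method for this search loses a factor logarithmic in the degree, even for fractional solutions~\cite{BBLS23}, and that factor may be as large as the bound one wants to improve.

\paragraph{Our results.}
Call a sequence of arrivals and departures \emph{feasible} if the present clients can always be matched to distinct servers.
Our main result has no dependence on the degrees or on the number of servers.

\begin{restatable}{theorem}{thmupper}
\label{thm:upper}
There are an absolute constant $\Delta$ and a randomized online algorithm with the following guarantee.
On every feasible sequence with at most $n$ clients present at once, the load never exceeds $\Delta$, and the expected amortized recourse is $\bigO((\log\log n)^3)$.
\end{restatable}

The sequence is fixed in advance, that is, the adversary is oblivious.
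Randomness is used only for rounding, and the underlying fractional algorithm is deterministic.
If the present clients can always be served with load $a$ instead of $1$, splitting every server into $a$ copies gives load $\Delta a$ with the same recourse.

Our second result limits how far Theorem~\ref{thm:upper} can be improved.
We write $\log^{(i)}$ for the $i$-fold iterated logarithm.

\begin{restatable}{theorem}{thmlower}
\label{thm:lower}
Let $\Delta\ge1$ be an integer, let $G\ge2$ be even, and suppose that
\[
\log^{(3)} n\ \ge\ 2+(G+1)\log(8\Delta G+1).
\]
Then there is a feasible sequence with at most $n$ clients, each of degree $G$, on which every offline algorithm with load at most $\Delta$ has amortized recourse at least $G/8$.
\end{restatable}

For constant load, this gives amortized recourse $\Omega(\log^{(3)} n/\log^{(4)} n)$.
Conversely, constant amortized recourse requires load $(\log\log n)^{\Omega(1)}$.
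So departures make the constant recourse of~\cite{GKS14,BKPPS17} impossible, and no bound of the form $\bigO(\log^* n)$ can hold for general bipartite graphs.

Our bounds do not match, and we do not settle the problem of exact matching without departures studied in~\cite{BHR19,BBPSZ26}.
We also leave open whether a deterministic integral algorithm can achieve the guarantee of Theorem~\ref{thm:upper}.
The theorem concerns recourse only; we do not claim that our rounding step runs in polynomial time.

\paragraph{Outline and overview of techniques.}
Section~\ref{sec:prelim} fixes the model and collects two lemmas about binary trees.

Section~\ref{sec:upper} proves Theorem~\ref{thm:upper}.
The main idea is to replace the neighborhood of a client by a list of $\bigO(\log n)$ candidates, which changes over time.
The list contains the partners of the client in matchings computed at certain dyadic times.
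It also contains one more server, the \emph{anchor}, chosen on arrival by a least-recently-used rule.
Each client runs multiplicative weights on its list, and overloaded servers are penalized.
The difficulty is to show that clients rarely exhaust their lists.
A partner that entered the list only recently may have been overloaded rarely or never in the past, so that there seems to be nothing to charge to it.
Anchors resolve this: with a single choice per client, they supply the missing past event at all time scales simultaneously.
We then round the fractional solution by following a Gibbs distribution on matchings, losing only constant factors.

Section~\ref{sec:lower} proves Theorem~\ref{thm:lower} by an explicit construction.

Several tools that we use are standard.
Dyadic decompositions of time are common in offline dynamic algorithms, and we claim no novelty for using one.
Phases and multiplicative weights come from work on task systems and experts~\cite{BLS92,LW94,BB00}.
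Our height function is a form of the long-path decomposition of a tree~\cite{BFC04}.
The rounding combines a ratio estimate in the style of the Lov\'asz Local Lemma~\cite{HSS11} with the classical exchange of an alternating path between two matchings, as in~\cite{JS89}.

\section{Preliminaries}
\label{sec:prelim}

All logarithms are binary unless written as $\ln$.

\paragraph{The model.}
A set $S$ of servers is given, and initially no client is present.
An \emph{update} is either the arrival of a client $c$ with its neighborhood $N(c)\subseteq S$, or the departure of a present client.
The algorithm knows an upper bound $n$ on the number of clients present at once, and we may assume that $n$ exceeds a suitable constant.
After each update it outputs an \emph{assignment}, which maps every present client $c$ to a server in $N(c)$.
The \emph{load} is the largest number of clients assigned to one server.
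The \emph{recourse} is the number of times that a client changes its server, and the \emph{amortized recourse} is the recourse divided by the number of updates.

In a \emph{fractional assignment}, every present client $c$ has a probability distribution $x_c$ on $N(c)$, and the load of $s$ is $\sum_c x_c(s)$.
Changing $x_c$ to $x_c'$ contributes $\frac12\|x_c-x_c'\|_1$ to the recourse.

\paragraph{Blocks and heights.}
Consider a universe $\{0,\dots,2^q-1\}$.
A \emph{block} of \emph{level} $j$ is a subset of the form $\{i2^j,\dots,(i+1)2^j-1\}$.
The blocks form a complete binary tree, whose leaves we identify with the elements of the universe.
The two children of a non-leaf block $x$ are denoted by $x^-$ and $x^+$, in this order.
A set \emph{branches} at $x$ if it meets both $x^-$ and $x^+$.

Let $f$ be a function from the universe to the nonnegative integers.
Its \emph{height} $h_f$ equals $f$ on the leaves.
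For a non-leaf block $x$, we put
\[
h_f(x)=\max\{h_f(x^-),h_f(x^+)\}+\beta(x)
\qquad\text{and}\qquad
w_f(x)=\min\{h_f(x^-),h_f(x^+)\},
\]
where $\beta(x)=1$ if the support of $f$ branches at $x$, and $\beta(x)=0$ otherwise.
If $f$ takes only the values $0$ and $1$, then $h_f\le q+1$ and $w_f\le q$.

\begin{lemma}
\label{lem:weights}
We have $\sum_x w_f(x)\le 2\sum_t f(t)$, where $x$ ranges over the non-leaf blocks.
\end{lemma}

\begin{proof}
For every non-leaf block, $h_f(x^-)+h_f(x^+)=h_f(x)+w_f(x)-\beta(x)$.
Summing this identity gives $\sum_x w_f(x)=\sum_t f(t)+\sum_x\beta(x)-h_f(\text{root})$.
The number of blocks at which a set branches is at most the size of the set, so $\sum_x\beta(x)\le\sum_t f(t)$.
\end{proof}

Next, fix a family of pairwise disjoint nonempty intervals of the universe.
The \emph{apex} of an interval is the smallest block containing it.
Distinct intervals of the family have distinct apexes, because an interval with a non-leaf apex $x$ contains the last element of $x^-$.
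Let $\eta(x)$ be the largest number of apexes on a downward path starting at $x$.
For a non-leaf block, let $\mu(x)=\min\{\eta(x^-),\eta(x^+)\}$.

\begin{lemma}
\label{lem:apex}
The following statements hold.
\begin{enumerate}[label=(\roman*)]
\item The number of intervals contained in a block $B$ equals $\eta(B)+\sum_{x\subseteq B}\mu(x)$, where $x$ ranges over non-leaf blocks.
\item Let $y_1\supsetneq y_2\supsetneq y_3\supsetneq y_4$ be the apexes of four intervals, and let a set $A$ meet all four intervals.
Then $A$ branches at some block $y$ with $y_1\supseteq y\supsetneq y_4$.
\item If the support of $f$ meets every interval contained in a block $x$, then $\eta(x)\le 3h_f(x)$.
If $x$ is not a leaf, then also $\mu(x)\le 3w_f(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows by induction, since $\eta(x^-)+\eta(x^+)=\eta(x)+\mu(x)-\ind[x\text{ is an apex}]$.

For (ii), none of the first three intervals is contained in $y_4$.
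Such an interval can meet $y_4$ only if it contains the first or the last element of $y_4$.
By disjointness, one of the three misses $y_4$.
Hence $A$ has an element in $y_1\setminus y_4$ and an element in $y_4$, and it branches at the smallest block containing both.

For (iii), suppose that a downward path from $x$ contains $r\ge1$ apexes.
Apply (ii) to the apexes numbered $1$ to $4$, then $4$ to $7$, and so on.
This gives $\lfloor (r-1)/3\rfloor$ distinct blocks on the path at which the support of $f$ branches.
Thus $h_f(x)\ge1+\lfloor (r-1)/3\rfloor\ge r/3$.
Applying this to both children gives the last claim.
\end{proof}

\section{Constant load with polyloglogarithmic recourse}
\label{sec:upper}

This section is devoted to the upper bound, which we recall here.

\thmupper*

The proof has two independent parts.
The first one, which is the core of the paper, solves the fractional problem.

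\begin{proposition}
\label{prop:fractional}
There is a deterministic online algorithm that, on feasible sequences with at most $n$ clients present at once, maintains a fractional assignment with load at most $1200$ and amortized recourse $\bigO((\log\log n)^3)$.
\end{proposition}

The second part shows that rounding costs only constant factors.

\begin{proposition}
\label{prop:rounding}
Let $\Delta_0$ be a positive integer.
Suppose that a deterministic online algorithm maintains a fractional assignment with load at most $\Delta_0$.
Then there is a randomized online algorithm that maintains an assignment with load at most $16\Delta_0$.
On a sequence of $u$ updates on which the fractional algorithm has recourse $r$, its expected recourse is at most $8r+2u$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:upper} using Propositions~\ref{prop:fractional} and~\ref{prop:rounding}]
Apply Proposition~\ref{prop:rounding} to the algorithm of Proposition~\ref{prop:fractional}.
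The load is at most $\Delta=19200$, and the expected amortized recourse is $\bigO((\log\log n)^3)$.
\end{proof}

We prove Proposition~\ref{prop:fractional} in Sections~\ref{sec:lists} to~\ref{sec:fractional}, and Proposition~\ref{prop:rounding} in Section~\ref{sec:rounding}.

\subsection{Short lists of candidate servers}
\label{sec:lists}

Let $k\ge1$, $H=2^k-1$, and $D=k+1$.
In this subsection and the next, time is the universe $\{0,\dots,2^H-1\}$.
There are $m$ clients.
Each client $c$ is present during an interval of times beginning at its arrival time $\sigma_c$, and the arrival times are distinct.
For each time $t$, fix a matching $M_t$ that covers the clients present at time $t$.
We write $M_t(c)$ for the server matched to $c$.

When a client $c$ arrives, it selects an \emph{anchor} $\alpha(c)\in N(c)$.
This is the neighbor that was least recently selected as an anchor, with preference given to neighbors that were never selected.
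Let $E_s$ be the set of times at which $s$ is selected, so that $\sum_s|E_s|=m$.

\begin{definition}
\label{def:list}
Let $c$ be present at time $t$.
Its \emph{list} $L_c(t)$ consists of $\alpha(c)$ and of the servers $M_r(c)$ for all $r\in[\sigma_c,t]$ such that
\begin{itemize}
\item $r$ is the first time of a block containing $t$, or
\item $r-1$ is the last time of a block containing $\sigma_c$.
\end{itemize}
\end{definition}

The list is a subset of $N(c)$ of size at most $2H+3$, and it can be determined at time $t$.
The next lemma is the reason for having anchors.

\begin{lemma}
\label{lem:anchor}
Let $x$ be a block, and let $Z_x$ be the set of clients that arrive during $x$ and are present at time $1+\max x$.
There is a map $\pi_x\colon Z_x\to S$, sending at most two clients to any server, such that for every $c\in Z_x$,
\begin{enumerate}[label=(\roman*)]
\item $\pi_x(c)\in L_c(t)$ for all $t>\max x$ at which $c$ is present, and
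\item $E_{\pi_x(c)}$ meets $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $c$ is the first client to select $\alpha(c)$ during $x$, put $\pi_x(c)=\alpha(c)$.
Otherwise, put $\pi_x(c)=M_{1+\max x}(c)$.
Each of the two rules sends at most one client to any server, and (i) holds by Definition~\ref{def:list}.
Under the first rule, (ii) is clear.
Under the second rule, $\alpha(c)$ had already been selected during $x$ when $c$ arrived.
It was the least recently selected neighbor of $c$, so every neighbor of $c$ had been selected during $x$.
\end{proof}

Now give every server $s$ an arbitrary set $A_s$ of times, called its \emph{marks}, and let $N=\sum_s|A_s|$.
In the algorithm, marks will record that a server was overloaded.
A \emph{window} of a client $c$ is an interval $W$ of times at which $c$ is present, such that every server in $L_c(\min W)$ has a mark in $W$.
The following lemma says that, apart from a small allowance per client, there are only constantly many windows per mark.

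\begin{lemma}
\label{lem:windows}
For every client, fix a family of pairwise disjoint windows.
The total number of these windows is at most $100N+200D^2m$.
\end{lemma}

\subsection{Counting windows}
\label{sec:windows}

We prove Lemma~\ref{lem:windows} by using Lemmas~\ref{lem:weights} and~\ref{lem:apex} in two different universes.
The first is time.
The second is the set of levels $\{0,\dots,H\}$, which has size $2^k$.

A \emph{segment} is a downward path in the tree of time blocks whose set of levels is a block of the second universe.
For a server $s$, let $J_s$ be the set of time blocks at which $A_s\cup E_s$ branches.
For a segment $y$ with at least two nodes, let $f$ be the indicator function of the levels of the nodes in $y\cap J_s$.
We define $\omega_s(y)$ to be the value of $w_f$ on the set of levels of $y$.
For a one-node segment, we put $\omega_s(y)=0$.
Note that $\omega_s(y)\le k$.

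Let $U_s$ be the set of time blocks that meet $E_s$ or contain at least $D^2$ marks of $s$.
This set is closed under taking ancestors.
Define
\[
\Omega=\sum_{s\in S}\ \sum_{\text{segments }y\subseteq U_s}\omega_s(y).
\]

\begin{lemma}
\label{lem:omega}
We have $\Omega\le 3N+(D^2+2)m$.
\end{lemma}

\begin{proof}
Fix $s$.
The minimal blocks of $U_s$ are pairwise disjoint, so there are at most $|E_s|+|A_s|/D^2$ of them.
Partition the tree $U_s$ into that many downward paths or fewer, each ending at a minimal block, and consider one such path $Q$.

By Lemma~\ref{lem:weights}, applied to the indicator function of the levels of $Q\cap J_s$, the segments contained in $Q$ contribute at most $2|Q\cap J_s|$.
Any other segment whose lowest node lies on $Q$ contains the top node of $Q$, and it is then determined by its length.
There are at most $k$ such segments, and together they contribute at most $k^2\le D^2$.

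Since $|J_s|\le|A_s|+|E_s|$, the server $s$ contributes at most $2(|A_s|+|E_s|)+D^2|E_s|+|A_s|$.
Summing over $s$ proves the lemma.
\end{proof}

The next lemma explains how these quantities are charged.

\begin{lemma}
\label{lem:path}
Let $P$ be a downward path of time blocks, and let $\mathcal I$ be a family of disjoint subpaths of $P$.
Suppose that for every segment $y\subseteq P$ containing a member of $\mathcal I$, we are given a server $s(y)$ such that all members of $\mathcal I$ contained in $y$ meet $J_{s(y)}$.
Then
\[
|\mathcal I|\le 2D^2+3\sum_y\omega_{s(y)}(y),
\]
where the sum ranges over these segments.
\end{lemma}

\begin{proof}
Identify the nodes of $P$ with their levels, so that $\mathcal I$ is a family of disjoint intervals of the second universe.
Partition $P$ into at most $2k$ maximal segments.
At most $2k$ members of $\mathcal I$ are not contained in one of them.
In a maximal segment $B$, we count the members by Lemma~\ref{lem:apex}(i).
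We have $\eta(B)\le k+1=D$.
Moreover, $\mu(y)=0$ if $y$ contains no member of $\mathcal I$, and otherwise $\mu(y)\le3\omega_{s(y)}(y)$ by Lemma~\ref{lem:apex}(iii).
Finally, $2k+2kD\le 2D^2$.
\end{proof}

We can now count the windows.

\begin{proof}[Proof of Lemma~\ref{lem:windows}]
From now on, ``window'' refers to a member of one of the fixed families.
Let $\eta_c$ and $\mu_c$ be the functions of Lemma~\ref{lem:apex} for the windows of a client $c$.
The following is immediate from Definition~\ref{def:list}.
\begin{equation}
\label{eq:partner}
\parbox{0.85\textwidth}{If a block $x$ with $\min x>\sigma_c$ contains a window of $c$, then $c$ is present at time $\min x$, and $M_{\min x}(c)$ has a mark in every window of $c$ contained in $x$.}
\end{equation}

Let $x_0\subset x_1\subset\dots\subset x_H$ be the blocks containing $\sigma_c$; we call this the \emph{chain} of $c$.
Whenever $x_j=x_{j+1}^-$, we call $x_{j+1}^+$ a \emph{hanging block} of $c$.
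The hanging blocks partition the times after $\sigma_c$.
Hence every window of $c$ either lies in a hanging block or has its apex on the chain.
Let $r_c$ be the number of windows of the latter kind, and put $g=9D^2$.
By Lemma~\ref{lem:apex}(i), the number of windows of $c$ is
\begin{equation}
\label{eq:split}
\sum_B\sum_{x\subseteq B}\mu_c(x)
\;+\;\sum_B\min\{\eta_c(B),g\}
\;+\;\sum_B\max\{\eta_c(B)-g,0\}
\;+\;r_c,
\end{equation}
where $B$ ranges over the hanging blocks of $c$.
We bound the sum of each term over all clients.

\medskip\noindent\emph{The first term.}
Suppose that $\mu_c(x)>0$ for a block $x$ inside a hanging block, and let $s=M_{\min x}(c)$.
By~\eqref{eq:partner} and Lemma~\ref{lem:apex}(iii), we have $\mu_c(x)\le3w_f(x)$ for $f=\ind_{A_s}$.
Each pair $(s,x)$ is used by at most one client, since $M_{\min x}$ is a matching.
By Lemma~\ref{lem:weights}, the total is at most $6N$.

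\medskip\noindent\emph{The second term.}
For a server $s$, put $f_s=\ind_{A_s}+g\ind_{E_s}$.
Let $B=y^+$ be a hanging block with $\eta_c(B)>0$.
Then $c\in Z_{y^-}$, so we may take $s=\pi_{y^-}(c)$.
By Lemma~\ref{lem:anchor}(ii), we have $h_{f_s}(y^-)\ge g$.
By Lemma~\ref{lem:anchor}(i), the server $s$ has a mark in every window of $c$ contained in $B$, and so $h_{f_s}(y^+)\ge\eta_c(B)/3$.
Therefore
\[
\min\{\eta_c(B),g\}\le3w_{f_s}(y).
\]
Each pair $(s,y)$ is used by at most two clients.
By Lemma~\ref{lem:weights}, the total is at most $12(N+gm)$.

\medskip\noindent\emph{The third term.}
Let $B$ be a hanging block with $\eta:=\eta_c(B)>g$.
Choose apexes $y_1\supsetneq\dots\supsetneq y_\eta$ of windows of $c$ inside $B$.
Let $P$ be the path from $y_1$ down to $y_{\eta-D^2+1}$.
Every node of $P$ contains at least $D^2$ windows of $c$.
For $1\le i\le\lfloor(\eta-D^2)/3\rfloor$, let $I_i$ be the subpath from $y_{3i-2}$ down to the parent of $y_{3i+1}$.
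These subpaths are disjoint.

For a segment $y\subseteq P$ with top node $z$, put $s(y)=M_{\min z}(c)$.
By~\eqref{eq:partner}, this server has a mark in every window of $c$ contained in $z$.
This has two consequences.
First, $y\subseteq U_{s(y)}$.
Second, by Lemma~\ref{lem:apex}(ii), every $I_i$ contained in $y$ meets $J_{s(y)}$.
Lemma~\ref{lem:path} now gives
\[
\eta\le D^2+2+6D^2+9\sum_y\omega_{s(y)}(y)\le g+9\sum_y\omega_{s(y)}(y).
\]
The hanging blocks of a client are disjoint and $M_{\min z}$ is a matching, so each pair of a server and a segment is used at most once.
The total is at most $9\Omega$.

\medskip\noindent\emph{The fourth term.}
Let $W_1,\dots,W_r$, with $r=r_c$, be the windows whose apexes lie on the chain, in order of time.
Let $x_{j_i}$ be the apex of $W_i$.
If $j_i\ge1$, then $W_i$ meets both children of $x_{j_i}$ and contains no time before $\sigma_c$.
Hence $x_{j_i-1}$ is the earlier child, and all later windows lie entirely after it.
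As apexes are distinct, it follows that $j_1<\dots<j_r$, and that $W_{i+2}$ lies entirely after $x_{j_i}$.

For $1\le i\le\lfloor r/3\rfloor$, let $I_i$ be the part of the chain between $x_{j_{3i-2}}$ and $x_{j_{3i}}$, both included.
Consider a segment $y$ of the chain that contains some $I_i$, and let $x$ be its lowest node.
The window $W_{3i}$ lies after $x_{j_{3i-2}}\supseteq x$.
Thus $c\in Z_x$, and we put $s(y)=\pi_x(c)$.
By Lemma~\ref{lem:anchor}(ii), the set $E_{s(y)}$ meets $x$, so $y\subseteq U_{s(y)}$.
By Lemma~\ref{lem:anchor}(i), the server $s(y)$ has a mark in $W_{3i}\subseteq x_{j_{3i}}\setminus x_{j_{3i-2}}$.
The smallest block containing both this mark and an element of $E_{s(y)}\cap x$ lies in $I_i\cap J_{s(y)}$.
This argument applies to every $I_i$ contained in $y$, so Lemma~\ref{lem:path} gives
\[
r_c\le 2+6D^2+9\sum_y\omega_{s(y)}(y)\le 8D^2+9\sum_y\omega_{s(y)}(y).
\]
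Each pair of a server and a segment is used by at most two clients.
The total is at most $8D^2m+18\Omega$.

\medskip
Adding the four bounds for~\eqref{eq:split} and applying Lemma~\ref{lem:omega}, the number of windows is at most
\[
18N+116D^2m+27\Omega\le 99N+(143D^2+54)m\le100N+200D^2m.\qedhere
\]
\end{proof}

\subsection{The fractional algorithm}
\label{sec:fractional}

In this subsection, we prove Proposition~\ref{prop:fractional}.
Let $H=2^k-1$ be the smallest number of this form with $H\ge2\log n$.
Put $D=k+1$ and $R=\lceil\log(2H+3)\rceil$.
Both $D$ and $R$ are $\bigO(\log\log n)$.

We divide the updates into \emph{epochs} of $n$ consecutive updates.
At the beginning of an epoch, the algorithm discards its state and processes the present clients one by one as new arrivals.
Thus an epoch involves $m\le2n$ clients.
Within an epoch, a clock starts at $0$ and advances by one at every arrival, every departure, and every \emph{tick}, which is an operation described below.
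Matchings $M_t$, anchors, and lists are defined with respect to this clock.
The matchings exist because the sequence is feasible.

Each client works in \emph{phases}, the first of which begins at its arrival.
In a phase that begins at time $t$, the client uses the fixed list $L_c(t)$.
For $s\in L_c(t)$, let $\nu_s$ be the number of ticks at $s$ after time $t$.
The client maintains the distribution
\[
x_c(s)=\frac{2^{-\nu_s}}{\sum_{s'\in L_c(t)}2^{-\nu_{s'}}}\qquad(s\in L_c(t)).
\]
As soon as $\nu_s\ge R$ for all $s\in L_c(t)$, the phase is \emph{completed}, and the next one begins at the time of the tick that completed it.

After each arrival or departure, as long as some server has load greater than $1200$, the algorithm performs a tick at one such server.
A tick does nothing except to update the counters, and thereby the distributions and phases.
When no overloaded server remains, the algorithm outputs the current fractional assignment.

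\begin{proof}[Proof of Proposition~\ref{prop:fractional}]
Consider any initial part of an epoch that takes at most $2^H$ clock steps.
Let $T$ be its number of ticks, and let $\Phi$ be the total number of phases begun.
At a tick at $s$, we say that each client $c$ receives a \emph{hit} of size $x_c(s)$, measured just before the tick.
Let $X$ be the total size of all hits.
Ticks occur only at overloaded servers, so
\begin{equation}
\label{eq:hits}
X\ge1200\,T.
\end{equation}

We first bound the hits within one phase.
The quantity $\sum_s2^{-\nu_s}$ starts at a value of at most $2H+3\le2^R$.
It is at least $2^{-R}$ throughout the phase, including its end.
A hit of size $z$ multiplies it by $1-z/2\le e^{-z/2}$.
Hence the hits in the phase have total size at most $4R\ln2<3R$, and so $X\le3R\Phi$.

Next we bound the number of phases.
Declare every $R$-th tick at each server to be a mark, so that $N\le T/R$.
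If a phase begins at time $t$ and is completed at time $t'$, then every server in $L_c(t)$ has at least $R$ ticks in $[t,t']$, and hence a mark.
So $[t,t']$ is a window.
The odd-numbered completed phases of a client give disjoint windows.
By Lemma~\ref{lem:windows},
\[
\Phi\le2(100N+200D^2m)+m\le200\,T/R+401D^2m.
\]
Thus $X\le600\,T+1203RD^2m$.
Together with~\eqref{eq:hits}, this yields
\[
T\le3RD^2m,\qquad X=\bigO(RD^2m),\qquad\Phi=\bigO(D^2m).
\]

The part considered therefore takes at most $3n+6RD^2n<n^2\le2^H$ steps.
Consequently the clock never runs out, every sequence of ticks terminates, and these bounds hold for the entire epoch.

A hit of size $z$ changes the distribution of a client by at most $z$ in total variation, and beginning a new phase changes it by at most $1$.
The recourse in an epoch, including the restart, is thus at most $X+\Phi=\bigO(RD^2m)$.
In the first epoch, $m$ is at most the number of updates.
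Every later epoch has $m\le2n$ and is preceded by $n$ updates of the previous epoch.
So the amortized recourse is $\bigO(RD^2)=\bigO((\log\log n)^3)$.
\end{proof}

\subsection{Rounding with constant overhead}
\label{sec:rounding}

It remains to prove Proposition~\ref{prop:rounding}.
Split every server into $16\Delta_0$ \emph{slots}.
Turn $x_c$ into a distribution $y_c$ on slots by dividing $x_c(s)$ equally among the slots of $s$.

Call a set $V$ of clients, equipped with such distributions, \emph{light} if $\sum_{c\in V}y_c(z)\le1/8$ for every slot $z$.
Give a matching $M$ that assigns all clients of $V$ to distinct slots the weight $\prod_{c\in V}y_c(M(c))$.
Let $Z(V)$ be the total weight of these matchings, with $Z(\emptyset)=1$.
Let $\gamma_V$ be the distribution that chooses a matching with probability proportional to its weight.
We write $V+p$ for $V$ together with one additional client whose distribution is $p$.

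\begin{lemma}
\label{lem:ratio}
If $V$ is light and $p$ is any distribution on slots, then $0<Z(V)/2\le Z(V+p)\le Z(V)$.
\end{lemma}

\begin{proof}
We use induction on $|V|$, the empty case being clear.
By induction, $Z(V)\ge Z(V-c)/2>0$ for every $c\in V$.
Under $\gamma_V$, a slot $z$ is therefore occupied with probability at most
\[
\sum_{c\in V}y_c(z)\,\frac{Z(V-c)}{Z(V)}\le\frac14.
\]
The ratio $Z(V+p)/Z(V)$ is the probability that an independent sample from $p$ is unoccupied, so it lies in $[3/4,1]$.
\end{proof}

The \emph{distance} between two matchings is the number of clients that they treat differently, where a client covered by only one of them counts as well.
For two distributions on matchings, let $d(\cdot,\cdot)$ be the minimum expected distance over all couplings.
This is a metric.

\begin{lemma}
\label{lem:coupling}
Let $V$ be light, and let $p,p'$ be distributions on slots for the same additional client.
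Then
\[
d(\gamma_V,\gamma_{V+p})\le2
\qquad\text{and}\qquad
d(\gamma_{V+p},\gamma_{V+p'})\le8\cdot\tfrac12\|p-p'\|_1.
\]
\end{lemma}

\begin{proof}
Let $c_0$ be the additional client.
Sample $M$ from $\gamma_V$ and, independently, $M'$ from $\gamma_{V+p}$.
In the union of $M$ and $M'$, the component of $c_0$ is a path $c_0,z_0,c_1,z_1,\dots,c_j,z_j$.
Here $M'(c_i)=z_i$, $M(c_i)=z_{i-1}$ for $i\ge1$, and $z_j$ is unoccupied in $M$.

Exchange the edges of $M$ and $M'$ along this path.
This turns $M$ into a matching $\widetilde M$ of $V+p$, and $M'$ into a matching $\widetilde M'$ of $V$.
The map $(M,M')\mapsto(\widetilde M',\widetilde M)$ is an involution that preserves the product of the two weights.
Hence $\widetilde M$ has distribution $\gamma_{V+p}$, and its distance from $M$ is $j+1$.

Fix $\ell\ge1$, distinct clients $c_1,\dots,c_\ell\in V$, and slots $z_0,\dots,z_{\ell-1}$.
Repeated use of Lemma~\ref{lem:ratio} gives
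\begin{align*}
\Pr[M(c_i)=z_{i-1}\text{ for }1\le i\le\ell]&\le2^\ell\prod_{i=1}^{\ell}y_{c_i}(z_{i-1}),\\
\Pr[M'(c_i)=z_i\text{ for }0\le i<\ell]&\le2^\ell\,p(z_0)\prod_{i=1}^{\ell-1}y_{c_i}(z_i).
\end{align*}
Multiply these bounds, and sum over $c_\ell,z_{\ell-1},\dots,c_1,z_0$ in this order.
Each sum over a client is at most $1/8$, and each sum over a slot is at most $1$.
Thus $\Pr[j\ge\ell]\le4^\ell8^{-\ell}=2^{-\ell}$, and the expectation of $j+1$ is at most $2$.
This proves the first inequality.

For the second, let $\delta=\frac12\|p-p'\|_1$.
There are distributions $p_0,p_1,p_2$ with $p=(1-\delta)p_0+\delta p_1$ and $p'=(1-\delta)p_0+\delta p_2$.
Weights are linear in the distribution of the additional client, so
\[
\gamma_{V+p}=(1-\theta)\gamma_{V+p_0}+\theta\gamma_{V+p_1},
\qquad\text{where}\quad
\theta=\delta\,\frac{Z(V+p_1)}{Z(V+p)}\le2\delta.
\]
The same holds for $p'$ with $p_2$ in place of $p_1$.
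The two mixtures thus share a common part of mass at least $1-2\delta$.
By the first inequality and the triangle inequality, any two of the distributions $\gamma_{V+p_i}$ are at distance at most $4$.
The remaining mass therefore contributes at most $8\delta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rounding}]
Let $\gamma^t$ be the distribution on matchings defined by the fractional assignment after the $t$-th update.
We pass from one fractional assignment to the next by changing one client at a time.
Every intermediate assignment has load at most $2\Delta_0$, and hence is light.
Let $r_t$ be the fractional recourse of the $t$-th update.
Since exactly one client arrives or departs, Lemma~\ref{lem:coupling} gives $d(\gamma^{t-1},\gamma^t)\le8r_t+2$.

The algorithm holds a matching distributed as $\gamma^{t-1}$.
It samples the next matching from the conditional distribution given by an optimal coupling of $\gamma^{t-1}$ and $\gamma^t$.
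Both distributions depend only on the updates seen so far, so the algorithm is online.
Its expected recourse is at most $8r+2u$.
Every slot holds at most one client, so the load is always at most $16\Delta_0$.
\end{proof}

This completes the proof of Theorem~\ref{thm:upper}.

\section{A lower bound for offline algorithms}
\label{sec:lower}

We now turn to the lower bound.

\thmlower*

The lifetime of every client will consist of $G$ periods, and in its $i$-th period the client has exclusive use of its $i$-th server.
This makes the sequence feasible.
We then place marks so that each neighbor of a client has a mark in all but at most one of its periods.
A client that rarely moves is thus often found on a server at one of the marks of that server.
The point of the construction is that very few marks are needed.
Marks in the periods after the $i$-th are shared by clients on the same branch of a tree.
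Marks in the periods before the $i$-th are shared by clients on different branches.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Put $C=8\Delta G$, $K=C+1$, and $\Lambda=4^{K^{G+1}}$.
For a vector $a=(a_0,\dots,a_G)\in\{1,\dots,C\}^{G+1}$ and $0\le i\le G$, define
\[
\lambda_i=K^{G+1}-\sum_{j=i}^{G}a_jK^j
\qquad\text{and}\qquad
L_i=4^{\lambda_i}.
\]
Then $1\le\lambda_0<\dots<\lambda_G<K^{G+1}$.
In particular, every $L_i$ is even, $L_i\ge4L_{i-1}$, and $L_0+\dots+L_G\le\Lambda$.

\medskip\noindent\emph{Clients and servers.}
Take the complete $C$-ary tree of depth $2\Lambda$, and let time be the preorder numbering of its nodes.
A leaf is a string $\tau=(\tau_1,\dots,\tau_{2\Lambda})$ of digits.
Let $\tau[\ell]$ be the time of its ancestor at depth $\ell$.
This time depends only on $\tau_1,\dots,\tau_\ell$ and is strictly increasing in $\ell$.

There is one client for every triple $(\tau,\sigma,a)$, where $\tau$ is a leaf, $\sigma\in\{0,\dots,\Lambda-1\}$, and $a$ is a vector as above.
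The number of clients is $m=\Lambda C^{G+1+2\Lambda}$.
For such a client, put $\ell_i=\sigma+L_0+\dots+L_i$.
Its $i$-th \emph{period}, for $1\le i\le G$, is the time interval $[\tau[\ell_{i-1}],\tau[\ell_i])$.
The client is present exactly during its $G$ periods.
At each time, departures are processed before arrivals.

For $1\le i\le G$, put $p_i=\ell_{i-1}-L_{i-1}/2\in\{1,\dots,2\Lambda\}$.
The $i$-th neighbor of the client is the server with the name
\[
\bigl(i,\ p_i,\ a\text{ without its entry }a_i,\ \tau\text{ without its digit }\tau_{p_i}\bigr).
\]
For each $i$, there are at most $2\Lambda\,C^G C^{2\Lambda-1}=2m/C^2$ names.

\medskip\noindent\emph{Feasibility.}
We match every client, during its $i$-th period, to its $i$-th neighbor.
Consider two distinct clients with the same $i$-th neighbor, and write $p$ for their common value of $p_i$.
The name of the server, together with $a_i$ and $\tau_p$, determines the client.
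So the two clients differ in $\tau_p$ or in $a_i$.
We show that their $i$-th periods are disjoint.

Since $\ell_{i-1}\ge p$, the $i$-th period of a client lies within the subtree of the depth-$p$ ancestor of its leaf.
If the digits $\tau_p$ differ, these subtrees occupy disjoint time intervals.

Otherwise the leaves are equal.
Use primes for the second client, and assume that $a_i<a_i'$.
Then
\[
\lambda_{i-1}\ge\lambda_i-CK^{i-1}\ge\lambda_i-K^i+1\ge\lambda_i'+1,
\]
so $L_{i-1}\ge4L_i'$.
It follows that
\[
\ell_i'=p+L_{i-1}'/2+L_i'\le p+2L_i'\le p+L_{i-1}/2=\ell_{i-1}.
\]
Hence the $i$-th period of the second client ends before that of the first begins.
This proves that the sequence is feasible.

\medskip\noindent\emph{Marks.}
Let $s$ be the $i$-th neighbor of a client, and write $p=p_i$.
For each $j\in\{1,\dots,G\}\setminus\{i\}$, we give $s$ a mark in the $j$-th period of this client.
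\begin{itemize}
\item For $j<i$, the mark is at time $\tau[\ell_{j-1}]$.
The depth $\ell_{j-1}$ is determined by $p$ and $a$, and $\ell_{j-1}\le\ell_{i-2}<p$.
So this time depends only on $j$, the name of $s$, and $a_i$.
\item For $j>i$, the mark is at time $\tau[q_j]$, where $q_j=p+L_{i+1}+\dots+L_j$.
We have $\ell_j-q_j=L_{i-1}/2+L_i\in(0,L_j]$, so $\ell_{j-1}\le q_j<\ell_j$ as required.
The numbers $L_{i+1},\dots,L_G$ do not depend on $a_i$.
So this time depends only on $j$, the name of $s$, and $\tau_p$.
\end{itemize}
Every server therefore has at most $CG$ distinct marks.
The total number of marks is at most
\[
G\cdot\frac{2m}{C^2}\cdot CG=\frac{Gm}{4\Delta}.
\]

\medskip\noindent\emph{Counting reassignments.}
Fix any sequence of assignments with load at most $\Delta$.
For each time, consider the assignment after all updates of that time.
Group the periods of every client into $G/2$ consecutive pairs, which gives $Gm/2$ pairs in total.
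Every neighbor of the client has a mark in each of its pairs.
If the client is not reassigned within a pair, it is therefore assigned to some server at a mark of that server inside the pair.
A mark accounts for at most $\Delta$ pairs in this way.
So at most $Gm/4$ pairs contain no reassignment, and the recourse is at least $Gm/4$.
There are $2m$ updates, so the amortized recourse is at least $G/8$.

Finally, $\log m\le\Lambda^2$.
Hence $\log\log m\le4K^{G+1}$ and $\log^{(3)}m\le2+(G+1)\log(8\Delta G+1)$.
By the assumption of the theorem, $m\le n$.
\end{proof}

\end{document}
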